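\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=22mm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{rema}[prop]{Remark}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\O{\Omega}
\def\ve{\varepsilon}
\def\H{\mathcal H}
\def\M{\mathbf M}
\def\wsp{W^{s,p}}
\def\tN{\widetilde N}
\def\tu{\tilde u}
\def\hG{\widehat G}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1.} #2\\}

\title{The weak closure of smooth maps in $\wsp(\O;N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\O$ be a ball in $\R^n$ and $N$ a compact connected manifold. Let $s>0$ and $1<p<\infty$ be such that $k=sp$ is an integer, with $2\le k<n$. We prove that $u\in\wsp(\O;N)$ is the weak limit of a sequence of smooth $N$-valued maps if and only if its topological singularities bound a rectifiable $(n-k)$-chain of finite mass with coefficients in $\pi_k(N)$. Nothing is assumed about the topology of $N$, and the criterion involves $s$ and $p$ only through their product. The key tool is a regularization method which converts bounds of arbitrarily low order into bounds in $\wsp$. When $0<s<1$, we also compute exactly the relaxed Gagliardo energy, thus obtaining a nonlocal Bethuel--Brezis--Coron formula for all targets. The case $sp=1$ is not covered.
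\end{abstract}

\section{Introduction}

Let $\O$ be the unit ball of $\R^n$ and let $N\subset\R^m$ be a smooth compact connected manifold without boundary. Given $s>0$ and $1<p<\infty$, we ask which elements of
\[
\wsp(\O;N)=\{u\in\wsp(\O;\R^m);\ u(x)\in N\text{ a.e.}\}
\]
are limits of smooth maps. We write $H_S^{s,p}$ for the strong closure of $C^\infty(\overline\O;N)$, and $H_W^{s,p}$ for its sequential weak closure. [Thus $u\in H_W^{s,p}$ if $u$ is the a.e.\ limit of a sequence of smooth $N$-valued maps which is bounded in $\wsp$.]

When $sp<n$, the set $H^{s,p}_S$ is the whole space exactly when $\pi_{[sp]}(N)=0$. This is due to Bethuel \cite{Be91} for $s=1$ (see also Hang and Lin \cite{HL}), to Bousquet, Ponce and Van Schaftingen \cite{BPV15} for integer $s$, and to Brezis and Mironescu \cite{BM15} for $s<1$. The values of $s$ left open in \cite{BM15} were settled by Detaille \cite{D}.

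Weak convergence comes into play when $sp$ is an integer, since a homotopy class can then concentrate with bounded energy. We assume throughout that
\begin{equation}\label{hyp}
k=sp\ \text{ is an integer},\qquad 2\le k<n,\qquad\text{and we set }d=n-k.
\end{equation}
Smooth maps are weakly dense in $W^{1,k}$ if $N$ is $(k-1)$-connected (Haj\l asz \cite{H94}); see \cite{PR,HR15} for other positive results. They are not weakly dense in general. This was discovered by Bethuel \cite{Be20} for $W^{1,3}(\O;\mathbb S^2)$, and Detaille and Van Schaftingen \cite{DV1} found counterexamples for all $k\ge2$ and $s\ge1$. The problem is therefore to identify $H_W^{s,p}$.

We need three notions, which are discussed in detail in Section \ref{s3}. Let $\tN$ be the universal covering of $N$, and let $G=\pi_k(\tN)\simeq\pi_k(N)$.
\begin{enumerate}[a)]
\item A \emph{bubble} is a Lipschitz map $f:\R^k\to N$ which is constant outside a compact set, together with a lifting $\tilde f:\R^k\to\tN$. It has a class $[\tilde f]\in G$. For $\alpha\in G$, we let $|\alpha|$ be the infimum of $\int_{\R^k}|\nabla f|^k$ over the bubbles of class $\alpha$.
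\item Let $S=\partial[0,1]^{k+1}$. A property holds for \emph{generic} $\gamma:S\to\O$ if, for each Lipschitz $\gamma:S\to\R^n$, it holds for $\gamma+h$ for a.e.\ $h\in\R^n$ such that $\gamma(S)+h\subset\O$. Each $u\in\wsp(\O;N)$ has a natural lifting $\tu$, and for generic $\gamma$ the map $\tu\circ\gamma$ has a homotopy class $c_u(\gamma)\in G$. The \emph{charge} $c_u$ records the topological singularities of $u$.
\item A \emph{chain} $T$ consists of a countably $d$-rectifiable set $\Sigma\subset\O$, a measurable orientation of its normal spaces, and a measurable $\theta:\Sigma\to G$ of \emph{finite mass}, that is, $\int_\Sigma|\theta|\,d\H^d<\infty$. For generic $\gamma$, the intersection index $T\cdot\gamma=\sum_{\gamma(a)\in\Sigma}\pm\theta(\gamma(a))$ is a well-defined element of $G$. We call $T$ a \emph{connection} of $u$ if
\begin{equation}\label{conn}
c_u(\gamma)+T\cdot\gamma=0\quad\text{for generic }\gamma.
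\end{equation}
\end{enumerate}
For example, if $n=k+1$ and $u$ has finitely many singular points, then a connection is a weighted network of curves which obeys Kirchhoff's law, has sources at these points, and may end on $\partial\O$.

Here is our main result.

\begin{theo}\label{t1}
Assume \eqref{hyp}, with $s>0$ and $1<p<\infty$. Let $u\in\wsp(\O;N)$. Then:
\begin{enumerate}[a)]
\item $u\in H_S^{s,p}$ if and only if $c_u(\gamma)=0$ for generic $\gamma$.
\item $u\in H_W^{s,p}$ if and only if $u$ has a connection.
\end{enumerate}
\end{theo}

The substance of the theorem is part b), and in particular the fact that the criterion does not see $s$. Since the spaces $W^{s,k/s}(\O;N)$ decrease as $s$ increases, we obtain at once

\begin{coro}\label{cor}
Let $0<s_0<s$ and $s_0p_0=sp=k$. Then
\[
H_W^{s,p}=\wsp(\O;N)\cap H_W^{s_0,p_0}.
\]
In particular, weak density in $W^{s_0,p_0}(\O;N)$ implies weak density in $\wsp(\O;N)$.
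\end{coro}

Thus each positive result for $s=1$ holds for all $s>1$, and each counterexample for $s=1$ remains one for all $s<1$.

\begin{rema}
For integer $s$, part a) is a theorem of Bousquet, Ponce and Van Schaftingen \cite{BPV25}, a special case of which is used below. Detaille, Mironescu and Xiao \cite{DMX} describe the strong closure in fractional spaces by differential forms, under assumptions on $N$.

The closest earlier results on b) concern $s=1$ and $n=k+1$. For simply connected $N$, Hardt and Rivi\`ere \cite{HR08} proved that the rational part of the charge of a weak limit is carried by a rectifiable set. When $\pi_1(N)$ acts trivially on $\pi_k(N)$, Canevari and Orlandi \cite{CO} characterized $H_W^{1,k}$ by the finiteness of a relaxed flat norm of the singular set.
\end{rema}

We next turn to a quantitative form of b), in the range $0<s<1$ studied in \cite{BM15}. Set
\[
e_u(x)=\int_\O\frac{|u(x)-u(y)|^p}{|x-y|^{n+k}}\,dy,\qquad E(u)=\int_\O e_u,
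\]
and define the relaxed energy
\[
\overline E(u)=\inf\big\{\liminf E(u_j);\ u_j\in C^\infty(\overline\O;N),\ u_j\to u\text{ a.e.}\big\}.
\]
The same notation $e_f$, $E(f)$ is used on other domains; on subsets of $\R^k$ the kernel is $|x-y|^{-2k}$. Let $\|\alpha\|$ be the infimum of $E(f)$ over the bubbles of class $\alpha$. It is comparable to $|\alpha|$ (Corollary \ref{norms}). We set
\[
\M(T)=\int_\Sigma\|\theta\|\,d\H^d,\qquad L(u)=\inf\{\M(T);\ T\text{ is a connection of }u\}\in[0,\infty].
\]

\begin{theo}\label{t2}
Assume \eqref{hyp}, with $0<s<1$. For every $u\in\wsp(\O;N)$ we have
\[
\overline E(u)=E(u)+\kappa\,L(u),\qquad\text{where }\ \kappa=\int_{\R^d}\frac{d\xi}{(1+|\xi|^2)^{(n+k)/2}}=\frac{\pi^{d/2}\,\Gamma(k)}{\Gamma((n+k)/2)}.
\]
\end{theo}

\begin{rema}
The model for Theorem \ref{t2} is the formula of Bethuel, Brezis and Coron \cite{BBC} in $H^1(B^3;\mathbb S^2)$. For extensions to situations governed by homology, see \cite{GM}; for $H^{1/2}(\R^2;\mathbb S^1)$, see Millot and Pisante \cite{MP}. For $s=1$, arbitrary targets and domains of dimension $k$, the cost of bubbling was computed by Detaille and Van Schaftingen \cite{DV2}.
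\end{rema}

We do not know the answers to the following questions.

\noindent{\bf Open Problem 1.} In the setting of Corollary \ref{cor}, does weak density in $\wsp(\O;N)$ always imply weak density in $W^{s_0,p_0}(\O;N)$?

\noindent{\bf Open Problem 2.} What replaces Theorem \ref{t2} when $sp=1$ and $\pi_1(N)$ is not abelian?

\bigskip
\noindent{\bf The main ideas of the proofs.}
In \cite{BM15}, a map is restricted to the skeleton of a generic grid and then extended homogeneously. We do this only in a few cubes, and before extending we rebuild the map on the $k$-skeleton from finitely many of its values. These are selected by bisecting the faces for as long as the map oscillates on their boundaries. The number of bisections is controlled by the weakest norms of the scale $W^{s,k/s}$, and it controls the strongest ones.

To state the outcome, let $\varphi_t$ be a standard mollifier, and let $\Pi\in C_c^\infty(\R^m;\R^m)$ agree near $N$ with the nearest point projection.

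\begin{theo}\label{t3}
Assume \eqref{hyp}, with $1<p<\infty$. Let $0<s_0<1$, $s_0p_0=k$ and $1<\lambda\le2$. Let $v\in W^{s_0,p_0}(\lambda\O;N)$ satisfy $c_v=0$, and let $e_v$ be its $W^{s_0,p_0}$-energy density. For $0<t<(\lambda-1)/C$ there exists $w\in C^\infty(\overline\O;N)$ such that
\[
\|w-\Pi(v*\varphi_t)\|^p_{\wsp(\O)}\le C\mathcal I+t,\qquad \|w-\Pi(v*\varphi_t)\|_{L^1(\O)}\le Ct^k\mathcal I+t,
\]
where $\mathcal I=\int_{\{e_v>t^{-k}/C\}}e_v$. The constant $C$ does not depend on $\lambda$, $v$ or $t$.
\end{theo}

The two halves of Theorem \ref{t2} come from the next statements, in which $0<s<1$.

\begin{theo}\label{t4}
If $u_j\in C^\infty(\overline\O;N)$ and $u_j\to u$ a.e., then $\liminf E(u_j)\ge E(u)+\kappa L(u)$.
\end{theo}

\begin{theo}\label{t5}
Let $T$ be a connection of $u\in\wsp(\O;N)$ and let $\delta>0$. There exists $v\in\wsp(\O;N)$ such that $c_v=0$, $|\{v\ne u\}|\le\delta$ and $E(v)\le E(u)+\kappa\M(T)+\delta$.
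\end{theo}

For local energies, sharp lower bounds are obtained by slicing along parallel planes. For the nonlocal energy $E$, we slice instead along planes with a \emph{random slope}, whose law reproduces the Gagliardo kernel exactly (Lemma \ref{local}). We must also show that the energy which does not concentrate on a rectifiable set creates no charge. For this purpose we move the vertices of a finely triangulated sphere independently, and we use the Lov\'asz local lemma.

Theorem \ref{t3} is proved in Section \ref{s4}, Theorem \ref{t4} in Sections \ref{s5} and \ref{s6}, and Theorem \ref{t5} in Section \ref{s7}.

\tableofcontents

\section{Proof of Theorems \ref{t1} and \ref{t2} using Theorems \ref{t3}--\ref{t5}}

We use the following Gagliardo--Nirenberg inequalities, on a ball or on the whole space \cite[Theorem 1]{BM18}. [The exceptional cases in \cite{BM18} do not occur, since $k\ge2$.]
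\begin{align}
\|f\|_{W^{s_1,p_1}}^{p_1}&\le C\|f\|_{L^\infty}^{p_1-p_2}\|f\|_{W^{s_2,p_2}}^{p_2}&&\text{if }0<s_1<s_2\le k,\ s_ip_i=k,\label{gn1}\\
\|f\|_{\wsp}&\le C\|f\|_{W^{1,k}}^{1-\vartheta}\|f\|_{W^{k,1}}^{\vartheta}&&\text{if }1<s<k,\ \vartheta=(s-1)/(k-1).\label{gn2}
\end{align}
We also use the continuity of composition \cite{BM01}: if $f_i\to f$ in $\wsp(\O)$ and $\|f_i\|_{L^\infty}\le C$, then $\Pi(f_i)\to\Pi(f)$ in $\wsp(\O)$. Writing $u^\lambda=u(\cdot/\lambda)$, we find that each $u\in\wsp(\O;N)$ satisfies
\begin{equation}\label{moll}
\lim_{\lambda\searrow1}\ \lim_{t\to0}\ \Pi(u^\lambda*\varphi_t)=u\quad\text{in }\wsp(\O).
\end{equation}
Fix $0<s_0<\min\{s,1\}$ and let $p_0=k/s_0$.

\begin{proof}[Proof of Theorem \ref{t1} a)]
If $u\in H^{s,p}_S$, then $u\in H_S^{s_0,p_0}$ by \eqref{gn1}, and $c_u=0$ by Lemma \ref{cont} b) below. Conversely, if $c_u=0$, we apply Theorem \ref{t3} to $v=u^\lambda$. Since $\mathcal I\to0$ as $t\to0$, we conclude by \eqref{moll}.
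\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
The inequality $\ge$ is Theorem \ref{t4}. The maps $v$ given by Theorem \ref{t5} belong to $H_S^{s,p}$, by Theorem \ref{t1} a). Letting $\delta\to0$, we obtain $\overline E(u)\le E(u)+\kappa\M(T)$ for each connection $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1} b)]
By Theorem \ref{t2} and Corollary \ref{norms}, $u$ has a connection if and only if $u\in H_W^{s_0,p_0}$. By \eqref{gn1}, we have $H_W^{s,p}\subset H_W^{s_0,p_0}$.

Assume conversely that $u\in\wsp(\O;N)$ is the a.e.\ limit of smooth maps $u_j$ which are bounded in $W^{s_0,p_0}$. For fixed $\lambda$ and $t$, we have $\Pi(u_j^\lambda*\varphi_t)\to\Pi(u^\lambda*\varphi_t)$ in $C^k(\overline\O)$. By \eqref{moll}, there are $\lambda_i\searrow1$, $t_i<(\lambda_i-1)/C$ and $j_i$ such that the smooth maps $v_i=u_{j_i}^{\lambda_i}$ satisfy $\Pi(v_i*\varphi_{t_i})\to u$ in $\wsp$. Apply Theorem \ref{t3} to $v_i$ and $t_i$. The quantities $\mathcal I$ are bounded. Hence the resulting smooth maps are bounded in $\wsp$ and converge to $u$ in $L^1$.
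\end{proof}

\section{Bubbles, charges and chains}\label{s3}

In this section, $0<s<1$. [For larger $s$, the charge is defined through the embedding \eqref{gn1}.]

\subsection{Pointwise gradients}

Following Haj\l asz \cite{H96}, we say that a Borel function $g:X\to[0,\infty]$ is a \emph{gradient} of a map $f$ from $X$ into a metric space if
\[
\dist(f(x),f(y))\le|x-y|^s\,(g(x)+g(y)),\quad\forall\,x\ne y\in X.
\]

\begin{lemm}\label{grad}
a) If $X$ is a ball or the whole space, then $Ce_f^{1/p}$ is a gradient of $f$.

b) Let $X$ be compact, with $\H^\ell(X\cap B(x,r))\ge r^\ell/C$ for $x\in X$ and $r\le\diam X$, and let $sq>\ell$. If $g(x)$ and $g(y)$ are finite, then $\dist(f(x),f(y))\le C|x-y|^{s-\ell/q}\|g\|_{L^q(X)}$.
\end{lemm}

\begin{proof}
a) Average the triangle inequality through $z$ over $z\in X\cap B(x,|x-y|)$.

b) Let $r_i=2^{-i}|x-y|$. Pick $x_i\in X\cap B(x,r_i)$ with $g(x_i)\le Cr_i^{-\ell/q}\|g\|_{L^q}$, and pick $y_i$ similarly. Then $f(x_i)\to f(x)$ and $f(y_i)\to f(y)$, and we sum along the sequence $\dots,x_1,x_0,y_0,y_1,\dots$
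\end{proof}

\subsection{Bubbles}

Fix $\delta_0>0$ much smaller than the convexity radius of $N$. Geodesic balls of radius $O(\delta_0)$, in $N$ or in $\tN$, are called \emph{small}. Maps at uniform distance $O(\delta_0)$ are homotopic. Convex combinations of points in a small ball of $N$ are defined by applying $\Pi$, and this definition lifts to $\tN$.

Let $\Delta$ be an oriented $k$-cube or $k$-simplex, and let $f:\Delta\to\tN$ be continuous, with $\diam f(\partial\Delta)<\delta_0$. We let $b(f)\in G$ be the class of $f$ relative to a small ball containing $f(\partial\Delta)$. Since $\partial\Delta$ is connected, the condition on the diameter may be checked in $N$.

Assume that a $k$-sphere is subdivided into such cells $\tau$, and that $f$ is continuous, with $\diam f(\partial\tau)<\delta_0$ for each $\tau$. A \emph{flattening} $f^\flat$ of $f$ is a continuous map which equals $f$ on each $\partial\tau$ and sends $\tau$ into a closed ball of radius $\diam f(\partial\tau)$. As $\tN$ is simply connected, the homotopy addition theorem gives
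\begin{equation}\label{add}
[f]=[f^\flat]+\sum_\tau b(f_{|\tau}).
\end{equation}
The same holds on a subdivided cube, for classes relative to the boundary.

\begin{lemm}\label{base}
In the definitions of $|\alpha|$ and $\|\alpha\|$, the value of $\tilde f$ at infinity may be prescribed. Both functions are even and subadditive.
\end{lemm}

\begin{proof}
Let $\chi_0:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $\Lambda\ge1$, set $\chi_\Lambda(y)=\chi_0(\Lambda^{-1}\log|y|)$. Let $f$ be a bubble, constant outside the unit ball. Let $c:[0,1]\to N$ be the projection of a smooth path from the prescribed point to $\tilde f(\infty)$. Then
\begin{equation}\label{neck}
f^\Lambda=c\circ\chi_\Lambda+\big(f-f(\infty)\big)
\end{equation}
is a bubble with the same class as $f$ and with the prescribed value at infinity. Moreover,
\begin{equation}\label{neck2}
\int_{\R^k}|D^j(c\circ\chi_\Lambda)|^{k/j}\le C(c)\,\Lambda^{1-k/j},\quad 1\le j\le k.
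\end{equation}
By \eqref{gn1} and scaling, $E(c\circ\chi_\Lambda)\to0$ as $\Lambda\to\infty$. This proves the first claim. Subadditivity follows by placing two bubbles far apart, and evenness by a reflection.
\end{proof}

\begin{lemm}\label{small}
Let $\Delta\subset\R^k$ be a simplex with $0$ in its interior.

a) There exists $\ve_0>0$ with the following property. Let $f:\Delta\to N$ be Lipschitz, with gradient $g$ and lifting $\tilde f$. If $\|g\|_{L^p(\partial\Delta)}\le\ve_0$, then $b(\tilde f)$ is defined. If moreover $\|g\|_{L^p(\Delta)}\le\ve_0$, then $b(\tilde f)=0$.

b) Let $f_l:\Delta\to N$ be Lipschitz, with gradients $g_l$ tending to $0$ in $L^p(\partial\Delta)$ and in $L^p(\Delta\setminus B_\rho)$ for each $\rho>0$. Then $\|b(\tilde f_l)\|\le(1+o(1))E(f_l)+o(1)$.
\end{lemm}

\begin{proof}
Fix $y_*\in f(\partial\Delta)$. For $a\in\Delta$, let $r=r(a)=\dist(a,\partial\Delta)$. Compare $f(a)$ with $f(a')$, where $a'\in\partial\Delta\cap B(a,2r)$ satisfies $g(a')\le Cr^{-(k-1)/p}\|g\|_{L^p(\partial\Delta)}$. Together with Lemma \ref{grad} b) on $\partial\Delta$, this yields
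\begin{equation}\label{hardy}
|f(a)-y_*|\le(2r(a))^sg(a)+\delta,\qquad\text{with }\delta=C\|g\|_{L^p(\partial\Delta)},
\end{equation}
and $|f-y_*|\le\delta$ on $\partial\Delta$.

a) For $0<t\le1$, let $H(a,t)$ be the mean of $f$ over $(1-t)a+t\Delta$, and let $H(\cdot,0)=f$. The mean of $t^sg$ over this simplex is at most $C\|g\|_{L^p(\Delta)}$, since $sp=k$. Hence $\dist(H,N)\le C\ve_0$. By \eqref{hardy}, $|H(a,t)-y_*|\le C\ve_0$ for $a\in\partial\Delta$. Thus $\Pi\circ H$ deforms $f$ into a constant and keeps $\partial\Delta$ in a small ball.

b) We drop the index $l$. Let $P_\delta$ be the projection of $\R^m$ onto the closed ball $\overline B_\delta$. The map $y\mapsto y-P_\delta(y-y_*)$ is $1$-Lipschitz and moves points by at most $\delta$. The Lipschitz constant of $\Pi$ on the $\delta$-neighborhood of $N$ tends to $1$ as $\delta\to0$. Set $F=\Pi(f-P_\delta(f-y_*))$ in $\Delta$, and $F=y_*$ elsewhere. Then $F$ is a bubble of class $b(\tilde f)$, and
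\[
E(F)\le(1+o(1))E(f)+C\int_\Delta\frac{|F(a)-y_*|^p}{r(a)^k}\,da.
\]
By \eqref{hardy}, the last integrand is at most $Cg^p$. On $B_\rho$, with $\rho$ small, it is also at most $C$. We let $l\to\infty$ and then $\rho\to0$.
\end{proof}

\subsection{Charges and chains}

We endow $\tN$ with the distance $\min\{\dist,1\}$. By a theorem of Van Schaftingen \cite[Theorem 1.2 and Proposition 1.3]{VS23}, applied on the double of $\O$, each $u\in\wsp(\O;N)$ with $sp\ge2$ has a Borel lifting $\tu:\O\to\tN$ whose energy for this distance is finite, and this lifting is unique up to a deck transformation. These are the only liftings of $u$ that we consider. Deck transformations act on $G$ isometrically, so the choice of $\tu$ does not affect $L(u)$.

Let $\mathcal T_l$ be the triangulation of $S$ cut out by the hyperplanes $x_i\in2^{-l}\Z$ and $x_i-x_j\in2^{-l}\Z$. These triangulations are nested. If $f:S\to\tN$ has values at distance $<\delta_0$ at adjacent vertices of $\mathcal T_l$, we let $I_lf$ be the barycentric interpolation of these values.

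Let $g\in L^p$ be a gradient of $\tu$, extended by $0$. For each $\ve>0$ and each $\gamma$,
\begin{equation}\label{bc}
\big|\{h;\ g(\gamma(a)+h)>\ve2^{ls}\text{ for some }l\ge l_0\text{ and some vertex }a\text{ of }\mathcal T_l\}\big|\le C\sum_{l\ge l_0}2^{lk}|\{g>\ve2^{ls}\}|.
\end{equation}
The series converges, since $g\in L^p$ and $sp=k$. Therefore a generic $\gamma$ satisfies
\begin{equation}\label{reg}
2^{-ls}\max\{g(\gamma(a));\ a\text{ vertex of }\mathcal T_l\}\to0\quad\text{as }l\to\infty.
\end{equation}
For large $l$, the maps $I_l(\tu\circ\gamma)$ and $I_{l+1}(\tu\circ\gamma)$ are then defined and uniformly close. We \emph{define} $c_u(\gamma)$ as their common class. It vanishes if and only if $I_l(u\circ\gamma)$ is null-homotopic in $N$. For smooth $u$ we have $c_u=0$.

\smallskip
We turn to chains. What follows is valid for countably valued multiplicities in any normed abelian group whose nonzero elements have norms bounded away from $0$. [For $G$, this last property is part of Corollary \ref{norms}, whose proof does not use chains.] Let $\gamma$ be Lipschitz. Apply the area formula to $S\times\Sigma\ni(a,x)\mapsto x-\gamma(a)$. We find that, for a.e.\ $h$, the map $\gamma+h$ meets $\{\theta\ne0\}$ at finitely many points, at which it is differentiable and transversal. This defines $T\cdot(\gamma+h)$, and
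\begin{equation}\label{area}
\int\|T\cdot(\gamma+h)\|\,dh\le C(\operatorname{Lip}\gamma)^k\,\M(T).
\end{equation}

A \emph{disc} of radius $r$ is a graph $D=\{x'=\psi(x''),\ |x''|<r\}$, in orthonormal coordinates $(x',x'')\in\R^k\times\R^d$, with $\psi\in C^1(\overline B_r)$ and $\psi(0)=0$. Its center is the origin of these coordinates and its slope is $\sup|\nabla\psi|$. We write $[D]$ for the corresponding integer chain. Generically, $[D]\cdot\gamma$ is the linking number of $\gamma$ and $\partial D$, so it depends only on the homotopy class of $\gamma$ in $\R^n\setminus\partial D$. By rectifiability, for $\H^d$-a.e.\ $x\in\Sigma$ there are discs $D_r$ of center $x$, radius $r$ and slope $o(1)$ such that
\begin{equation}\label{disc}
\M\big((T-\theta(x)[D_r])\llcorner B(x,r)\big)=o(r^d)\quad\text{as }r\to0.
\end{equation}
By the Vitali covering theorem, for each $\delta>0$ there are finitely many discs $D_i\Subset\O$ with
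\begin{equation}\label{discs}
T=\sum\theta_i[D_i]+R,\qquad\sum\|\theta_i\|\,\H^d(D_i)\le\M(T)+\delta,\qquad\M(R)\le\delta.
\end{equation}

\begin{lemm}\label{cont}
a) For each $l$, let $\mathcal G_l$ be a dense set of maps $S\to\R^n$ which are affine on the simplices of $\mathcal T_l$. If \eqref{conn} holds for a.e.\ translate (contained in $\O$) of each $\gamma\in\bigcup\mathcal G_l$, then $T$ is a connection of $u$.

b) If $v_i\to v$ in $\wsp(\O;N)$ and $v_i$ has a connection $T_i$ with $\M(T_i)\to0$, then $c_v=0$.
\end{lemm}

\begin{proof}
a) A Lipschitz map $\gamma$ is the uniform limit of equi-Lipschitz maps $\gamma_i\in\bigcup\mathcal G_l$. It suffices to see that each term of \eqref{conn} takes the same value at $\gamma_i+h$ and at $\gamma+h$, except for a set of $h$ of measure $o(1)$. By \eqref{bc}, outside a set of arbitrarily small measure both charges are computed at a level $l_0$ independent of $i$. At this level, the finitely many values $\tu(\gamma_i(a)+h)$ converge in measure. For the index, \eqref{area} and \eqref{discs} reduce the claim to the case of a disc, where it follows from homotopy invariance.

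b) After passing to a subsequence, $v_i\to v$ a.e.\ and $\sum E(v_i-v)^{1/p}<\infty$. Then $v$ and all the $v_i$ have a common gradient in $L^p$. Hence, for generic $\gamma$, the vanishing of all their charges is decided at one level $l$, and $I_l(v_i\circ\gamma)\to I_l(v\circ\gamma)$ uniformly. We conclude by \eqref{area}.
\end{proof}

\section{Approximation by dyadic extensions. Proof of Theorem \ref{t3}}\label{s4}

In this section, gradients refer to the pair $(s_0,p_0)$. A \emph{cell} is a closed $k$-cube obtained from a $k$-face of a unit grid by zero or more bisections. We write $\ell(\tau)$ for the side of the cell $\tau$, and $\tau^+$ for its closed $\ell(\tau)$-neighborhood. We fix $\delta\ll\delta_0$ and set
\[
J[F]=\sum_{j=1}^k|D^jF|^{k/j}.
\]
The integral of $J$ over $\R^k$ is scale invariant. The idea of controlling topology by counting the dyadic regions where a map oscillates goes back to \cite{BBM}; see also \cite{VS20}.

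\begin{lemm}\label{whit}
Let $X$ be a finite union of unit $k$-faces, subdivided into a finite family $\mathcal P$ of cells. Let $\mathcal A$ be the set of cells which strictly contain a cell of $\mathcal P$. Let $f:X\to N$ satisfy $\diam f(\tau)\le2\delta$ for each $\tau\in\mathcal P$. Then there is a smooth $N$-valued map $W$, defined near $X$, such that
\[
|W-f|\le C\delta\quad\text{and}\quad J[W]\le C+C\sum_{\tau\in\mathcal A}\ell(\tau)^{-k}\,\mathbf 1_{\tau^+}\quad\text{on }X.
\]
Moreover, $W(x)=f(x)$ if $f$ is constant on $X\cap B(x,1/4)$.
\end{lemm}

\begin{proof}
The function $\rho(x)=\min\{1,\ \min_{\tau\in\mathcal P}(\ell(\tau)+\dist(x,\tau))\}$ is positive and $1$-Lipschitz. Take a Whitney partition of unity $(\psi_i)$, with supports of bounded overlap contained in balls $B(x_i,\rho(x_i)/20)$, and with $|D^j\psi_i|\le C\rho^{-j}$. Whenever $\operatorname{supp}\psi_i$ meets $X$, pick a point $y_i$ in the intersection. Set $W=\Pi(\sum\psi_if(y_i))$.

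Let $x\in X\cap\operatorname{supp}\psi_i$, and let $\tau\ni x$ and $\tau'\ni y_i$ belong to $\mathcal P$. Then $\ell(\tau)\ge\rho(x)>|x-y_i|$, and likewise $\ell(\tau')>|x-y_i|$. The distance between two disjoint cells is at least the smaller of their sides. Hence $\tau\cap\tau'\ne\emptyset$ and $|f(x)-f(y_i)|\le4\delta$. Therefore $W$ is $N$-valued near $X$, and on $X$ we have $|W-f|\le C\delta$ and $J[W]\le C\rho^{-k}$.

If $\rho(x)<1$, a cell which achieves the minimum defining $\rho(x)$ is contained in some $\tau\in\mathcal A$ with $\rho(x)<\ell(\tau)\le2\rho(x)$. Then $x\in\tau^+$, and the bound on $J[W]$ follows.
\end{proof}

\begin{lemm}\label{tree}
Let $f:\tau_0\to N$ be continuous on a cell $\tau_0$. Let $\mathcal D$ be a finite family of strict subcells such that $\diam f(\partial\tau)\le\delta$ for each cell $\tau\subset\tau_0$ not in $\mathcal D$. Then there are finitely many smooth bubbles $F_i$ such that
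\[
b(\tilde f)=\sum[\tilde F_i]\qquad\text{and}\qquad\sum\int_{\R^k}J[F_i]\le C\,\#\mathcal D.
\]
\end{lemm}

\begin{proof}
Let $\tau\notin\mathcal D$. Let $\mathcal P$ consist of the maximal strict subcells of $\tau$ which are not in $\mathcal D$. Let $\mathcal D_\tau\subset\mathcal D$ be the set of cells lying strictly between a cell of $\mathcal P$ and $\tau$. If $\tilde f^\flat$ is a flattening relative to $\mathcal P$, then by \eqref{add}
\[
b(\tilde f_{|\tau})=b(\tilde f^\flat)+\sum_{\tau'\in\mathcal P}b(\tilde f_{|\tau'}).
\]
If $\mathcal D_\tau=\emptyset$, then $f^\flat(\tau)$ lies in a small ball and $b(\tilde f^\flat)=0$. Otherwise, rescale $\tau$ to unit size. Extend $f^\flat$ to the concentric cube $3\tau$, with values in a ball of radius $\delta$ outside $\tau$, and by a constant outside $2\tau$. Lemma \ref{whit} gives a smooth bubble $F$ of class $b(\tilde f^\flat)$ with $\int J[F]\le C(1+\#\mathcal D_\tau)\le C\,\#\mathcal D_\tau$.

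Start from $\tau_0$ and repeat with the cells of $\mathcal P$. The families $\mathcal D_\tau$ are disjoint. The process may be stopped after finitely many steps, since $b(\tilde f_{|\tau})=0$ when $\tau$ is small.
\end{proof}

Fix $q$ such that $(k-1)/s_0<q<p_0$. Given $g\ge0$, we call a cell $\tau$ \emph{rough} if the mean of $(\ell(\tau)^{s_0}g)^q$ over $\partial\tau$ exceeds $\ve^q$. By Lemma \ref{grad} b), we may fix $\ve\le\delta$ so that a map with gradient $g$ oscillates by at most $\delta$ on the boundary of each cell which is not rough.

\begin{lemm}\label{count}
Let $n\ge k$ and $g\in L^{p_0}(\R^n)$. Let $\mu$ be a $\Z^n$-periodic Radon measure, and $\mu_z$ its translate by $z$. Summing over the rough cells of the grid $z+\Z^n$, we have
\[
\int_{[0,1]^n}\ \sum_{\tau\text{ rough}}\ell(\tau)^{-k}\mu_z(\tau^+)\,dz\le C(\mu)\int_{\{g>\ve/2\}}g^{p_0}.
\]
\end{lemm}

\begin{proof}
For dyadic $\ell\le1$, let $g_\ell=(\ell^{s_0}g/\ve)^q\,\mathbf 1_{\{\ell^{s_0}g>\ve/2\}}$. The mean of $g_\ell$ over the boundary of a rough cell of side $\ell$ is at least $1/2$. So, for a fixed cell $\tau$ of side $\ell$ of the grid $\Z^n$, the average number of $K\in\Z^n$ such that $\tau+z+K$ is rough is at most $2\int g_\ell$. The sum of $\mu(\tau^+)$ over the cells of side $\ell$, taken modulo $\Z^n$, is at most $C(\mu)$. Finally, since $s_0q<k$, we have $\sum_\ell\ell^{-k}g_\ell\le Cg^{p_0}\mathbf 1_{\{g>\ve/2\}}$.
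\end{proof}

\begin{coro}\label{norms}
For each order $s_0\in(0,1)$, we have $|\alpha|/C\le\|\alpha\|\le C|\alpha|$, and $\|\alpha\|\ge1/C$ if $\alpha\neq0$.
\end{coro}

\begin{proof}
The bound $\|\alpha\|\le C|\alpha|$ follows from \eqref{gn1} and scaling. Let $f$ be a bubble of class $\alpha$, constant outside $B_{1/4}$. Apply Lemma \ref{count} with $n=k$, $g=Ce_f^{1/p_0}$ and the Lebesgue measure. We find a unit cube containing $B_{1/4}$ with at most $CE(f)$ rough subcells. By Lemmas \ref{tree} and \ref{base}, $|\alpha|\le CE(f)$. If $CE(f)<1$, there is no rough subcell and $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
We dilate the domain by $1/t$, without changing notation. Thus $t=1$, and $\mathcal I$ is multiplied by $t^{-d}$. Let $V=v*\varphi_1$ and $g=Ce_v^{1/p_0}$, extended by $0$. If $C$ is large, then $g$ is a gradient of $v$ and, by Jensen's inequality,
\begin{equation}\label{close}
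|V(x)-v(y)|\le g(y)\quad\text{whenever }|x-y|\le\sqrt n.
\end{equation}

\step1{A smooth substitute for the homogeneous extension}
This is a simple form of the thickening of \cite{BPV15}. Consider the grid $\Z^n$, and write $x_Q$ for the center of the cube $Q$. For $x\in Q$, let $r_0(x)$ be the $(k+1)$-th smallest of the numbers $|(x-x_Q)_i|$. The set $X^*=\{r_0=0\}$ is the dual skeleton, of dimension $d-1$. For small $c>0$, the periodic function
\[
r(x)=c\,\Big(\sum_{\#I=k+1}\Big(\sum_{i\in I}\cos^2\pi x_i\Big)^{-1}\Big)^{-1/2}
\]
is smooth outside $X^*$, with $r_0/C\le r\le r_0$ and $|D^jr|\le Cr^{1-j}$. Let $\chi:\R\to[-1/2,1/2]$ be smooth, with $\chi(y)=\pm1/2$ for $\pm y\ge1/2$. Set
\[
\Psi(x)_i=(x_Q)_i+\chi\big((x-x_Q)_i/r(x)\big),\quad x\in Q\setminus X^*.
\]
The map $\Psi$ is smooth in $\R^n\setminus X^*$, since $\Psi_i$ is locally constant near $\{x_i\in\Z\}$. At least $d$ coordinates of $\Psi(x)$ are integers, so $\Psi$ sends each cube into its $k$-skeleton. Moreover $|D^j\Psi|\le Cr^{-j}$, whence
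\begin{equation}\label{chain}
|\nabla(F\circ\Psi)|\le Cr^{-1}|\nabla F|\circ\Psi,\qquad J[F\circ\Psi]\le Cr^{-k}\,(1+J[F])\circ\Psi.
\end{equation}
As $X^*$ has codimension $k+1$, we have $r^{-k}\in L^1_{loc}$. Let $\mu$ be the sum of $\Psi_\#(r^{-k}dx)$ and of the measure $\H^k$ on the $k$-skeleton.

\step2{Choice of the grid}
We translate the grid, together with $X^*$, $r$, $\Psi$ and $\mu$. By Lemma \ref{count}, the translation may be chosen, outside any given null set, so that
\begin{equation}\label{choice}
\#\{\text{rough cells}\}\le\sum_{\tau\text{ rough}}\ell(\tau)^{-k}\mu(\tau^+)\le C\mathcal I.
\end{equation}
Let $\mathcal C$ be the union of the closed cubes which meet $\overline\O$, and let $X$ be its $k$-skeleton. We may assume that $g$ is finite at the vertices of all the cells, and belongs to $L^{p_0}$ on their boundaries. We may also assume that the boundary of each $(k+1)$-face of $\mathcal C$ satisfies \eqref{reg} and has zero charge.

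Fix $l$ so large that no cell of side $\le2^{-l}$ is rough. By Lemma \ref{grad} b), $v$ has a continuous representative on the union of the boundaries of the cells of side $2^{-l}$, and it agrees with $v$ at the vertices. Fill in each of these cells inside a ball of radius $\delta$. We obtain a continuous map $f:X\to N$. [If $\ve$ was chosen small enough, then $f$ also oscillates by at most $\delta$ on all the smaller cells.] On the boundary of a $(k+1)$-face, $f$ is uniformly close to the interpolation $I_lv$, hence null-homotopic if $l$ is large. Thus
\begin{equation}\label{ext}
f\text{ extends continuously to the $(k+1)$-skeleton of }\mathcal C.
\end{equation}

\step3{Regularization on the skeleton}
Let $\mathcal P$ be the family of the maximal cells of $X$ which are not rough. Let $f^\flat$ be a flattening of $f$ relative to $\mathcal P$, and let $W$ be given by Lemma \ref{whit} applied to $f^\flat$. All the cells of $\mathcal A$ are rough. Call a cube of $\mathcal C$ \emph{bad} if it contains a rough cell, and let $U$ be the union of the cubes of $\mathcal C$ which touch a bad cube. By \eqref{choice},
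\begin{equation}\label{JW}
|U|+\int_{U\cap X}(1+J[W])\,d\mu\le C\mathcal I.
\end{equation}
If the cube $Q$ is not bad, then its $k$-faces belong to $\mathcal P$, and their boundaries contain points where $g\le\ve$. By \eqref{close},
\begin{equation}\label{good}
|W\circ\Psi-V|\le C\delta\quad\text{in each cube which is not bad.}
\end{equation}

\step4{Restoring the homotopy class}
On each unit face $\sigma\subset X$, lift $f$, and lift $f^\flat$ and $W$ accordingly. By \eqref{add}, $\tilde f$ differs from $\tilde f^\flat$ by the class $\sum_{\tau\in\mathcal P,\,\tau\subset\sigma}b(\tilde f_{|\tau})$. Lemma \ref{tree} writes this class as a sum of classes of smooth bubbles $F_i$, which we take constant outside the unit ball. Bubbles occur only on faces which contain a rough cell. Summing over all the faces, we have $\sum\int J[F_i]\le C\mathcal I$.

For each $i$, choose a point $a_i$ in the interior of the corresponding face, such that the measures $\eta^{-k}\mu(a_i+\eta\,\cdot)$ converge, as $\eta\to0$, to $m_i\H^k$ with $m_i\le C$. By the differentiation theorem such points form a set of positive measure, so we may take the $a_i$ distinct.

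Let $\xi:\R^k\to\R^k$ be smooth, equal to $0$ on $B_1$ and to the identity outside $B_2$. In the $k$-ball $B(a_i,2\eta)$, first replace $W(y)$ by $W(a_i+\eta\,\xi((y-a_i)/\eta))$. The new map has $J=O(\eta^{1-k})$ there, so that $\int J\,d\mu$ changes by $O(\eta)$. Next, in $B(a_i,\eta)$, replace the constant $W(a_i)$ by $F_i^\Lambda(e^\Lambda(y-a_i)/\eta)$, where $F_i^\Lambda$ is the bubble \eqref{neck} with value $\widetilde W(a_i)$ at infinity. The resulting map $W':X\to N$ is homotopic to $f$.

Write $W'=W''+B$, where $B$ is the sum of the rescaled necks $c_i\circ\chi_\Lambda-W(a_i)$. Both terms are bounded by a constant depending only on $N$. By \eqref{JW}, \eqref{neck2} and the choice of the $a_i$, if $\eta$ is small in terms of $\Lambda$, then
\begin{equation}\label{JB}
\int_{U\cap X}(1+J[W''])\,d\mu\le C\mathcal I,\qquad\int(|B|^k+|\nabla B|^k)\,d\mu\le C'\Lambda^{1-k},\qquad\int J[B]\,d\mu\le C'.
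\end{equation}
Here $C'$ depends on the paths $c_i$, but not on $\Lambda$.

\step5{Conclusion}
Let $\zeta:\mathcal C\to[0,1]$ be smooth, with uniformly bounded derivatives, equal to $1$ on the bad cubes and to $0$ outside $U$. Set
\[
w_0=\Pi\big(\zeta\,W'\circ\Psi+(1-\zeta)V\big).
\]
By \eqref{good}, on $\mathcal C\setminus X^*$ this map is smooth, $N$-valued and homotopic to $W'\circ\Psi$. Since $B\circ\Psi$ is supported in the bad cubes, \eqref{chain} and \eqref{JB} yield
\[
w_0-\Pi(V)=A+B\circ\Psi,\qquad\text{with }\ |A|\le C\,\mathbf 1_U\ \text{ and }\ \int J[A]\le C\mathcal I.
\]
As $\H^{n-1}(X^*)=0$, all these maps belong to $W^{k,1}$.

We return to the original scale. Then $\|A\|_{W^{k,1}(\O)}\le C\mathcal I$ and $\|A\|_{L^1}\le Ct^k\mathcal I$. By \eqref{gn1}, $\|A\|^p_{\wsp}\le C\mathcal I$. As $\Lambda\to\infty$, the map $B\circ\Psi$ stays bounded in $W^{k,1}\cap L^\infty$ and tends to $0$ in $W^{1,k}$. By \eqref{gn1} or \eqref{gn2}, it tends to $0$ in $\wsp$. [This is where we need $p>1$, that is, $s<k$.] So $w_0$ satisfies the required estimates, with $t/2$ in place of the last term $t$.

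It remains to prove that $w_0$ is a $W^{k,1}$-limit of maps in $C^\infty(\overline\O;N)$; by \eqref{gn1}, it is then a $\wsp$-limit. By \cite[Theorems 1.10 and 1.12]{BPV25}, a map in $W^{k,1}(\O;N)$, with $k<n$, is such a limit provided it is null-homotopic (in VMO) on a.e.\ translate of the boundary of each $(k+1)$-simplex in $\O$. Almost every translate misses $X^*$. Let then $\gamma:S\to\O\setminus X^*$ be continuous. The map $w_0\circ\gamma$ is homotopic to $f\circ\Psi\circ\gamma$. Now $\Psi\circ\gamma$ is homotopic to $\gamma$ in $\mathcal C$. So it is null-homotopic in $\mathcal C$ and, by cellular approximation, in the $(k+1)$-skeleton. We conclude by \eqref{ext}.
\end{proof}

\section{Concentration of energy}\label{s5}

From now on, $0<s<1$. We identify a point $\sigma\in(\R^n)^{k+1}$ with the affine map from a fixed $k$-simplex $\Delta$ which has these vertices. ``Almost every simplex'' refers to the Lebesgue measure on $(\R^n)^{k+1}$. If $P$ is a $d$-plane with oriented normal space, then $\sigma\cdot P\in\{0,\pm1\}$ is defined whenever $\sigma(\partial\Delta)$ misses $P$.

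We first study what happens at a point of concentration.

\begin{lemm}\label{local}
Let $P=\{0\}\times\R^d$. Let $w_l$ be smooth $N$-valued maps on balls exhausting $\R^n$, with liftings $\tilde w_l$. Assume that $e_{w_l}dx\to\Theta\,\H^d\llcorner P$ vaguely. Then there are $\alpha_l\in G$ such that:
\begin{enumerate}[a)]
\item In each bounded set of simplices, those for which $b(\tilde w_l\circ\sigma)$ is undefined or differs from $(\sigma\cdot P)\,\alpha_l$ form a set of measure $o(1)$.
\item $\kappa\limsup\|\alpha_l\|\le\Theta$.
\end{enumerate}
\end{lemm}

\begin{proof}
Write $b_l(\sigma)=b(\tilde w_l\circ\sigma)$, and let $\mathcal O=\{\sigma;\ \sigma\cdot P=1\}$. A simplex belongs to $\mathcal O$ when its projection on $\R^k$ is positively oriented and has $0$ in its interior. Hence $\mathcal O$ is open and connected. Let $\alpha_l$ be a most frequent value of $b_l$ on a fixed ball in $\mathcal O$.

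It suffices to prove that each subsequence has a further subsequence satisfying a) and b). So we may assume that $\|\alpha_l\|$ has a limit $\beta\in[0,\infty]$, and that $\sum_le_{w_l}\in L^1_{loc}(\R^n\setminus P)$. By Fubini's theorem, for a.e.\ $\sigma$,
\begin{equation}\label{ae}
\sigma(\partial\Delta)\cap P=\emptyset,\quad\text{and}\quad e_{w_l}\circ\sigma\to0\ \text{ in }L^1(\partial\Delta)\text{ and in }L^1_{loc}(\Delta\setminus\sigma^{-1}(P)).
\end{equation}

\step1{Proof of a)}
By Lemma \ref{small} a), if \eqref{ae} holds, then $b_l(\sigma)$ is defined for large $l$, and it is eventually $0$ if $\sigma$ misses $P$. By \eqref{add}, for a.e.\ $(k+1)$-simplex, the sum of $b_l$ over its oriented faces is eventually $0$. Such a simplex either misses $P$, or has exactly two faces which cross $P$, with opposite signs. It follows that $b_l(\sigma)=b_l(\sigma')$ for large $l$, for a.e.\ pair of simplices of $\mathcal O$ which differ by one vertex.

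Changing the vertices one at a time, we obtain the same conclusion for a.e.\ pair in any product of $k+1$ balls contained in $\mathcal O$. Since $\mathcal O$ is connected, there is a sequence $(\alpha'_l)$ such that, for a.e.\ $\sigma\in\mathcal O$, we have $b_l(\sigma)=\alpha'_l$ for large $l$. Exchanging two vertices takes care of the case $\sigma\cdot P=-1$. By dominated convergence, a) holds with $\alpha_l'$, and therefore $\alpha'_l=\alpha_l$ for large $l$.

\step2{Proof of b)}
The simplices of $\mathcal O$ are the graphs of affine maps $a\mapsto z+Aa\in\R^d$ over simplices of $\R^k$. By Fubini's theorem, we may fix a simplex $\Delta'\subset\R^k$, with $0$ in its interior, such that \eqref{ae} and the conclusion of Step 1 hold for a.e.\ $(z,A)$. Set $f_{l,z,A}(a)=w_l(a,z+Aa)$ for $a\in\Delta'$. By Lemma \ref{small} b),
\begin{equation}\label{slice}
\beta\le\liminf_lE(f_{l,z,A})\quad\text{for a.e. }(z,A).
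\end{equation}

We now take $A=Y/\sqrt\tau$, where $Y$ is a $d\times k$ matrix of independent standard Gaussian variables, and $\tau$ is an independent $\chi^2$ variable with $2k$ degrees of freedom. The law of $A$ is absolutely continuous. For each unit vector $e\in\R^k$, the density of $Ae$ at $\xi\in\R^d$ is proportional to
\[
\int_0^\infty\tau^{d/2}e^{-\tau|\xi|^2/2}\,\tau^{k-1}e^{-\tau/2}\,d\tau=C\,(1+|\xi|^2)^{-(n+k)/2}.
\]
Hence, for $a\ne a'$, the vector $A(a'-a)$ has the density
\begin{equation}\label{student}
\frac1\kappa\ \frac{|a-a'|^{2k}}{(|a-a'|^2+|\xi|^2)^{(n+k)/2}}.
\end{equation}
Let $R,\Lambda>0$ and $R'=R+\Lambda\diam\Delta'$. We replace $z+Aa$ by $z$, then drop the constraint on $A$, and finally use \eqref{student}. With the convention that integrands vanish where $w_l$ is not defined, we find
\begin{align*}
\mathbb E\Big[\mathbf 1_{|A|\le\Lambda}\int_{|z|<R}E(f_{l,z,A})\,dz\Big]
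&\le\int_{\Delta'}\int_{\Delta'}\int_{|z|<R'}\frac{\mathbb E\,|w_l(a,z)-w_l(a',z+A(a'-a))|^p}{|a-a'|^{2k}}\,dz\,da\,da'\\
&\le\frac1\kappa\int_{\Delta'\times\{|z|<R'\}}e_{w_l}.
\end{align*}
By \eqref{slice} and Fatou's lemma, $\kappa\,\beta\,\mathbb P(|A|\le\Lambda)\,R^d\le\Theta\,(R')^d$. We let $R\to\infty$ and then $\Lambda\to\infty$.
\end{proof}

When $\pi_1(N)$ is infinite, a bounded sequence in $G$ need not have a constant subsequence. We therefore enlarge $G$ temporarily. Fix a free ultrafilter $\mathfrak U$ on $\mathbb N$. Let $\hG$ be the group of bounded sequences $(\alpha_j)$ in $G$, two sequences being identified when they agree on a set in $\mathfrak U$. Its norm is $\lim_{\mathfrak U}\|\alpha_j\|$. The constant sequences form an isometric copy of $G$, and nonzero elements still have norm $\ge1/C$.

\begin{prop}\label{hatconn}
If $u_j\in C^\infty(\overline\O;N)$, $u_j\to u$ a.e.\ and $E(u_j)\to\mathcal E<\infty$, then $u$ has a connection $T$ with coefficients in $\hG$ such that $E(u)+\kappa\M(T)\le\mathcal E$.
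\end{prop}

\begin{proof}
Let $g\in L^p$ be a gradient of $\tu$.

\step1{We may choose the liftings so that $\tu_j\to\tu$ in measure}
For $F\ge0$ we have $\int_\O\int_\O\int_0^1F(x+t(y-x))\,dt\,dx\,dy\le C\int_\O F$. Apply this to $e_{u_j}+g^p$ and to $|u_j-u|$, and use Lemma \ref{grad} b) on segments. Outside a set of pairs $(x,y)$ of arbitrarily small measure, the restrictions of $u_j$ and $\tu$ to $[x,y]$ have a common modulus of continuity, and $u_j-u$ is small in $L^1([x,y])$ for large $j$. So $u_j$ and $u$ are uniformly close on $[x,y]$.

For such a pair, the deck transformation which brings $\tu_j(x)$ near $\tu(x)$ also brings $\tu_j(y)$ near $\tu(y)$. This transformation is thus independent of $x$ outside a set of measure $o(1)$. We normalize $\tu_j$ so that it is the identity. We write $b_j(\sigma)=b(\tu_j\circ\sigma)$.

\step2{The limiting measure}
After passing to a subsequence, $e_{u_j}dx$ converges weakly to a measure $\nu_0$ on $\overline\O$, of mass $\mathcal E$. By Fatou's lemma, $\nu_0\ge e_u\,dx$. Let $\nu=\nu_0+g^pdx$.

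The set where $\nu$ has positive upper $d$-density has $\sigma$-finite $\H^d$ measure \cite[2.10.19]{F}. It splits into a countably rectifiable part and a purely unrectifiable part. Using inner regularity, and Egorov's theorem on the complement of this set, we find disjoint compact sets $K_i$ such that $\nu=\sum\nu\llcorner K_i$ and each $K_i$ is of one of the following types.
\begin{enumerate}[(i)]
\item $K_i\subset\O$ lies in a $C^1$ manifold of dimension $d$ with oriented normal bundle. At each $x\in K_i$, with tangent plane $P_x$, we have
\begin{equation}\label{flat}
r^{-d}\nu_0(x+r\,\cdot)\to\Theta(x)\,\H^d\llcorner P_x\quad\text{and}\quad r^{-d}\int_{B(x,r)}g^p\to0\quad\text{as }r\to0.
\end{equation}
Here $\Theta$ is the density of $\nu_0$ with respect to $\H^d\llcorner K_i$.
\item $K_i\subset\partial\O$, or $K_i$ is purely unrectifiable with $\H^d(K_i)<\infty$. [This includes $\H^d$-null sets.]
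\item $\sup_yt^{-d}\nu(K_i\cap B(y,t))\to0$ as $t\to0$.
\end{enumerate}
We have used the fact that \eqref{flat} holds at $\H^d$-a.e.\ point of a $C^1$ manifold. Let $\Sigma$ be the union of the sets of type (i). Since $\Sigma$ is Lebesgue negligible,
\begin{equation}\label{total}
E(u)+\int_\Sigma\Theta\,d\H^d\le\mathcal E.
\end{equation}

\step3{The multiplicity}
Enumerate the closed balls of $(\R^n)^{k+1}$ with rational center and radius. For $x\in\Sigma$, let $U_l(x)$ be the first one which has radius $\ge c\,2^{-l}$ and consists of simplices $\sigma\subset B(x,2^{-l})$ such that $\sigma\cdot(x+P_x)=1$. It exists if $c=c(n)$ is small, and it depends measurably on $x$. Let $\alpha_j(x,l)$ be the value taken by $b_j$ on more than half of $U_l(x)$, or $0$ if there is no such value.

By \eqref{flat}, there are integers $j(x,l)$ such that the maps $w_l=u_{j_l}(x+2^{-l}\,\cdot)$ satisfy the assumption of Lemma \ref{local}, up to a rotation, for every choice of $j_l\ge j(x,l)$. By part a) of that lemma, $\alpha_l=\alpha_{j_l}(x,l)=\alpha_{j_l}(x,l+1)$ for large $l$. Since the $j_l$ are arbitrary, the following hold as $l\to\infty$, uniformly in $j\ge j(x,l)$:
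\begin{gather}
\big|\{\sigma\in\mathcal U;\ b_j(x+2^{-l}\sigma)\text{ is undefined or}\ne(\sigma\cdot P_x)\,\alpha_j(x,l)\}\big|\to0\quad\text{for bounded }\mathcal U,\label{near}\\
\kappa\|\alpha_j(x,l)\|\le\Theta(x)+o(1),\qquad\alpha_j(x,l+1)=\alpha_j(x,l)\ \text{ for large }l.\nonumber
\end{gather}
Thus, for large $l$, the sequence $(\alpha_j(x,l))_j$ defines an element $\theta(x)\in\hG$ independent of $l$, and $\kappa\|\theta(x)\|\le\Theta(x)$. This sequence depends on $x$ only through $U_l(x)$, so $\theta$ is countably valued and measurable. By \eqref{total}, the chain $T=(\Sigma,\theta)$ satisfies the desired estimate.

It remains to prove \eqref{conn}. By Lemma \ref{cont} a) and Fubini's theorem, it suffices to do so, for each $l_0$, for a.e.\ $\gamma:S\to\O$ which is affine on the simplices of $\mathcal T_{l_0}$.

\step4{Choice of $\gamma$}
For a finite measure $\lambda$, let $m(\lambda,\gamma)=\sup\{t^{-d}\lambda(B(\gamma(a),t));\ a\in S,\ 0<t\le1\}$. The set of $h$ such that $\gamma(S)+h$ meets a given ball of radius $5t$ has measure at most $C(\gamma)t^d$. By the Vitali covering lemma,
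\[
|\{h;\ m(\lambda,\gamma+h)>\ve\}|\le C(\gamma)\,\lambda(\R^n)/\ve.
\]
Combining this with the Besicovitch--Federer projection theorem \cite[3.3.13]{F} and the area formula, we see that a.e.\ $\gamma$ satisfies \eqref{reg} and the following.
\begin{enumerate}[a)]
\item $m(\sum_{i>i_0}\nu\llcorner K_i,\gamma)\to0$ as $i_0\to\infty$.
\item $\gamma$ misses all the sets of type (ii).
\item $\gamma$ meets each set of type (i) transversally, at finitely many points, which are interior to simplices of $\mathcal T_{l_0}$. In total, only finitely many of these points have $\theta\ne0$.
\end{enumerate}
We fix such a $\gamma$ and set $K=1+(k+1)\operatorname{Lip}\gamma$. Constants may now depend on $\gamma$.

Let $\ve>0$. Choose $i_0$ such that the quantity in a) is $<\ve$, and such that the crossings with $\theta\neq0$ occur on sets $K_i$ with $i\le i_0$. Let $F\subset S$ be the finite preimage of the sets $K_i$ of type (i) with $i\le i_0$. By transversality and compactness, the distance from $\gamma(a)$ to these sets is at least $c'\dist(a,F)$, with $c'>0$. Hence, if $\Lambda$ is large and then $t$ is small,
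\begin{equation}\label{far}
t^{-d}\,\nu\big(\overline B(\gamma(a),Kt)\big)\le C\ve\quad\text{whenever }\dist(a,F)\ge\Lambda t.
\end{equation}
Here $C$ does not depend on $\ve$, $i_0$ or $\Lambda$.

\step5{Proof of \eqref{conn}}
Let $t=2^{-l}$, with $l$ large. For each vertex $a$ of $\mathcal T_l$, choose $y_a$ uniformly at random in $B(\gamma(a),t)$, independently. Let $\gamma'$ be the piecewise affine map with these vertices, and let $\sigma_\tau$ be its restriction to the positively oriented $k$-simplex $\tau\in\mathcal T_l$.

We say that $\tau$ is \emph{near} $a\in F$ if $\dist(a,\tau)<\Lambda t$. In that case we set $\beta_\tau=(\sigma_\tau\cdot(x+P_x))\,\alpha_j(x,l)$, where $x=\gamma(a)$. The other simplices are \emph{far}, and for them we set $\beta_\tau=0$. Let $A_\tau$ be the event that one of the following occurs.
\begin{enumerate}[1)]
\item $\dist(\tu_j(y_a),\tu(\gamma(a)))>\delta_0$ for some vertex $a$ of $\tau$.
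\item $b_j(\sigma_\tau)$ is undefined or differs from $\beta_\tau$.
\end{enumerate}
We claim that, for large $l$, we have $\limsup_j\mathbb P(A_\tau)\le C\ve$ for all $\tau$.

Indeed, by Step 1, \eqref{reg} and Markov's inequality, the upper limit of the probability of 1) is at most $Ct^{-d}\int_{B(\gamma(a),Kt)}g^p$, with $a\in\tau$. This is at most $C\ve$, by \eqref{far} if $\tau$ is far and by \eqref{flat} otherwise.

Consider 2). If $\tau$ is near a point of $F$, then the law of $(\sigma_\tau-x)/t$ has bounded density and bounded support, uniformly in $l$, and we use \eqref{near}. Let $\tau$ be far. The map $u_j\circ\sigma_\tau$ has the gradient $Ct^se_{u_j}^{1/p}\circ\sigma_\tau$ on $\Delta$. The image under $\sigma_\tau$ of a given point of $\Delta$ has a density $\le Ct^{-n}$, supported in $B(\gamma(a),Kt)$. By Lemma \ref{small} a) and Markov's inequality, 2) has probability at most $Ct^{-d}\int_{B(\gamma(a),Kt)}e_{u_j}$. The claim now follows from \eqref{far}.

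Each $A_\tau$ is independent of the family of the $A_{\tau'}$ such that $\tau'\cap\tau=\emptyset$, hence of all but at most $C(k)$ of the other events. The Lov\'asz local lemma \cite{EL} asserts that, if $4C(k)\max_\tau\mathbb P(A_\tau)\le1$, then with positive probability no $A_\tau$ occurs. We choose $\ve$ accordingly, and we fix a large $l$. For each large $j$, we obtain a map $\gamma'$ for which no $A_\tau$ occurs.

The map $\tu_j\circ\gamma'$ is null-homotopic, since $u_j$ is smooth in $\O$. Its flattening is uniformly close to $I_l(\tu\circ\gamma)$, since 1) does not occur. By \eqref{add}, we get $c_u(\gamma)+\sum_\tau\beta_\tau=0$.

Let $a\in F$ and $x=\gamma(a)$. On the boundary of the union of the simplices near $a$, the distance from $\gamma$ to $x+P_x$ exceeds $t$, if $\Lambda$ was chosen large enough. On the other hand, $|\gamma'-\gamma|<t$. Hence the sum of $\sigma_\tau\cdot(x+P_x)$ over these simplices is the sign of the crossing of $\gamma$ at $a$. Therefore
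\[
c_u(\gamma)+\sum_{a\in F}\pm\,\alpha_j(\gamma(a),l)=0\quad\text{for all large }j.
\]
This is \eqref{conn} in $\hG$.
\end{proof}

\section{Connections with coefficients in $G$. Proof of Theorem \ref{t4}}\label{s6}

For chains with coefficients in $\hG$, write $T\sim T'$ if $T\cdot\gamma=T'\cdot\gamma$ for generic $\gamma$. We say that $T$ \emph{has boundary in} $G$ if $T\cdot\gamma\in G$ for generic $\gamma$. This is the case for each connection.

\begin{lemm}\label{desc}
Assume that $T$ has boundary in $G$, and let $\delta>0$. Then $T\sim Y+R$, where $Y$ has coefficients in $G$, $\M(Y)\le\M(T)+C\delta$ and $\M(R)\le C\delta$.
\end{lemm}

\begin{proof}
\step1{Discretization}
We use a variant of White's deformation operator \cite{W}. Consider the grid $z+\ve\Z^n$, and let $\lambda=1+3\sqrt n\,\ve$. For a $k$-face $\sigma$, let $\sigma^*$ be the dual $d$-cube, with normal space oriented by $\sigma$. For a chain $X$ and a.e.\ $z$, set
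\[
X^\sharp=\sum_{\sigma\subset\O}(X\cdot\sigma)\,[\lambda\sigma^*]\llcorner\O.
\]
This additive operation has the following properties, for small $\ve$.
\begin{enumerate}[a)]
\item The average of $\M(X^\sharp)$ over $z$ is at most $C\M(X)$. This follows from the area formula, as in \eqref{area}.
\item If $X$ has boundary in $G$, then so does $X^\sharp$, for a.e.\ $z$. Indeed, let $\gamma$ be generic. The map $\gamma/\lambda$ is null-homotopic in $\O/\lambda$, and the cubes which meet this ball lie in $\O$. By duality, the cellular cycle $\sum([\lambda\sigma^*]\cdot\gamma)\,\sigma$ bounds an integer combination of $(k+1)$-faces $Q\subset\O$. So $X^\sharp\cdot\gamma$ is an integer combination of the elements $X\cdot\partial Q\in G$.
\item If $B\Subset\O$ is a $d$-cube parallel to the axes, then $[B]^\sharp$ is a parallel box whose vertices are within $C\ve$ of those of $B$. Joining the two boundaries by segments, we get $[B]^\sharp\sim[B]+H$, where $H$ is an integer chain of mass $O(\ve)$.
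\end{enumerate}

\step2{Reduction to finitely many coefficients}
Write $T=\sum\theta_i[D_i]+R_1$ as in \eqref{discs}. By the deformation theorem \cite[4.2.9]{F}, $[D_i]\sim B_i+H_i'$, where $B_i$ is an integer combination of cubes as in c), and $H'_i$ is an integer chain of arbitrarily small mass. Thus
\[
T\sim T_1=\sum\theta_iB_i+R_2,\qquad\text{with }\M(R_2)\le2\delta.
\]
By Step 1, we may choose $\ve$ and $z$ so that $T_1^\sharp$ has boundary in $G$, $\M(R_2^\sharp)\le C\delta$, and $B_i^\sharp\sim[D_i]+H_i$, where the integer chains $H_i$ satisfy $\sum\|\theta_i\|\M(H_i)\le2\delta$. Then
\[
T_1^\sharp\sim\widehat Y=\sum\theta_i([D_i]+H_i)+R_2^\sharp,
\]
and $R=T-\widehat Y$ has mass at most $C\delta$.

\step3{Specialization}
The $\theta_i$ and the coefficients of $R_2^\sharp$ form a finite set $\mathcal S\subset\hG$. The abelian group $\Gamma$ generated by $\mathcal S$ is finitely presented, and $\Gamma\cap G$ is finitely generated. Represent the elements of $\mathcal S$ by sequences. For all $j$ in some set of $\mathfrak U$, taking the $j$-th terms then defines a homomorphism $\phi:\Gamma\to G$ which is the identity on $\Gamma\cap G$ and changes the norms of the elements of $\mathcal S$ by as little as we wish. Set
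\[
Y=\sum\phi(\theta_i)([D_i]+H_i)+\phi(R_2^\sharp).
\]
Then $\M(Y)\le\M(T)+C\delta$. For generic $\gamma$ we have $\widehat Y\cdot\gamma\in\Gamma\cap G$, so that $Y\cdot\gamma=\phi(\widehat Y\cdot\gamma)=\widehat Y\cdot\gamma$. Hence $T\sim Y+R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
We may assume that $E(u_j)$ has a finite limit. Let $T$ be given by Proposition \ref{hatconn}. In Lemma \ref{desc}, the remainder $R$ again has boundary in $G$. Iterating with $2^{-i}\delta$ in place of $\delta$, we find $T\sim Y_1+\dots+Y_i+R_i$, with $\sum\M(Y_i)\le\M(T)+C\delta$ and $\M(R_i)\to0$. By \eqref{area}, $\sum Y_i$ is a connection of $u$ with coefficients in $G$. Hence $L(u)\le\M(T)$.
\end{proof}

\begin{rema}
If the bounded subsets of $G$ are finite, then $\hG=G$. In this case, Proposition \ref{hatconn} and Theorem \ref{t2} show that the infimum $L(u)$ is attained whenever it is finite.
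\end{rema}

\section{Removing the singularities. Proof of Theorem \ref{t5}}\label{s7}

We insert dipoles, in the spirit of Brezis, Coron and Lieb \cite{BCL}, along small discs which approximate $T$. To make room for them, we use the opening technique of Brezis and Li \cite{BLi}. We write $\omega_d$ for the volume of the unit ball of $\R^d$.

\begin{lemm}\label{dipole}
Let $D\Subset\O$ be a disc of radius $r$ and slope $\le\ve$, and assume that $\tu$ is constant near $\overline D$. Let $f$ be a bubble of class $\theta$, with $\tilde f$ equal to this constant outside the unit ball. Then, for small $\eta>0$, there are maps $v_\eta\in\wsp(\O;N)$, with liftings equal to $\tu$ outside the $\eta r$-neighborhood of $D$, such that
\[
\limsup_{\eta\to0}E(v_\eta-u)\le(1+\ve)^{n+k}\kappa\,E(f)\,\omega_dr^d,\qquad c_{v_\eta}(\gamma)=c_u(\gamma)+\theta[D]\cdot\gamma\ \text{ for generic }\gamma.
\]
\end{lemm}

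\begin{proof}
Let $F=f-f(\infty)$ and $\lambda(x'')=\eta\,(r-|x''|)_+$. Set $v_\eta=u+W_\eta$, where
\[
W_\eta(x)=F\big((x'-\psi(x''))/\lambda(x'')\big)\ \text{ if }\lambda(x'')>0,\qquad W_\eta(x)=0\ \text{ otherwise}.
\]

\step1{The energy}
Extend $\psi$ to $\R^d$ with the same Lipschitz constant. The map $x\mapsto(x'-\psi(x''),x'')$ is $(1+\ve)$-bi-Lipschitz and preserves volume, so we may assume that $\psi=0$. By symmetry, the energy of $W_\eta$ on $\R^n$ is twice the integral over $\{\lambda(y'')<\lambda(x'')\}$. With $\lambda=\lambda(x'')$, substitute $x'=\lambda a$, $y'=\lambda a'$ and $y''=x''+\lambda\xi$. Setting $\mu=\lambda(y'')/\lambda$, we find that this energy equals
\[
2\int_{|x''|<r}dx''\iiint_{\{\mu<1\}}\frac{|F(a)-F(a'/\mu)|^p}{(|a-a'|^2+|\xi|^2)^{(n+k)/2}}\,da\,da'\,d\xi.
\]
We have $1-\mu\le\eta|\xi|$ and $|F(a')-F(a'/\mu)|\le C(1-\mu)$. So the numerator is at most $C\min\{1,|a-a'|+|\xi|\}^p$, and it vanishes unless $|a|\le1$ or $|a'|\le1$. Since $p>k$, dominated convergence applies. As $\eta\to0$, we have $\mu\to1$, and the condition $\mu<1$ becomes $\xi\cdot x''>0$. Integrating in $\xi$, we obtain the limit $\kappa E(f)\,\omega_dr^d$.

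The same majorant shows that the lifting of $v_\eta$ defined by $\tu$ and $\tilde f$ has finite energy.

\step2{The charge}
A generic $\gamma$ misses $\partial D$ and meets $D$ transversally, at finitely many points $a_i$. So $W_\eta\circ\gamma$ is continuous, and $\tu\circ\gamma$ is constant near its support. For large $l$, the class $c_{v_\eta}(\gamma)$ is therefore represented by the lifting of $I_l(u\circ\gamma)+W_\eta\circ\gamma$. Decreasing $\eta$ is a homotopy of this map. When $\eta$ is small, $W_\eta\circ\gamma$ is supported in disjoint small balls around the $a_i$. In each of them it inserts a bubble of class $\pm\theta$, the sign being that of the crossing. This gives the formula for $c_{v_\eta}$.
\end{proof}

\begin{lemm}\label{open}
Let $T$ be a connection of $u$, and let $B(x_0,10r)\subset\O$. Let $D$ be a disc of center $x_0$, radius $7r$ and slope $\le1$, let $\theta\in G$, and set $R=(T-\theta[D])\llcorner B(x_0,6r)$. Then there is a map $u'\in\wsp(\O;N)$, with a lifting constant in $B(x_0,2r)$ and equal to $\tu$ outside $B(x_0,5r)$, such that:
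\begin{enumerate}[a)]
\item $E(u'-u)\le CE(u_{|B(x_0,10r)})$.
\item $u'$ has a connection $T-R+R'$, where $R'$ is a chain in $B(x_0,6r)$ with $\M(R')\le C\M(R)$.
\end{enumerate}
\end{lemm}

\begin{proof}
By scaling, we may assume that $x_0=0$ and $r=1$. Let $\Phi(x)=\phi(|x|)x/|x|$, where $\phi$ is continuous, $\phi=0$ on $[0,3]$, $\phi$ is smooth with $\phi'>0$ on $[3,\infty)$, and $\phi(t)=t$ for $t\ge4$. For $h\in B_1$, let $\Phi_h(x)=\Phi(x-h)+h$. This map is constant in $B_2$, preserves $B_5$, and is the identity outside $B_5$. We shall take $u'=u\circ\Phi_h$.

\step1{The energy}
The change of variables $(x,y)\mapsto(x+h,y+h)$ gives
\[
\int_{B_1}E\big((u\circ\Phi_h)_{|B_6}\big)\,dh\le\int_{B_7}\int_{B_7}\frac{dx\,dy}{|x-y|^{n+k}}\int_{B_1}|u(\Phi(x)+h)-u(\Phi(y)+h)|^p\,dh.
\]
Let $\rho=|x-y|/14$. Insert the value $u(\Phi(x)+h+\xi)$ and average over $\xi\in B_\rho$. The inner integral is then bounded by
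\[
C\rho^{-n}\iint_{X,Y\in B_{10},\ |X-Y|\le C\rho}|u(X)-u(Y)|^p\,dX\,dY.
\]
After integration in $x$ and $y$, we obtain the bound $CE(u_{|B_{10}})$. The same change of variables and the Poincar\'e inequality give the same bound for $\int_{B_1}\|u\circ\Phi_h-u\|^p_{L^p}dh$. Since $u\circ\Phi_h-u$ vanishes outside $B_5$, a) holds on average. The same calculation shows that $\tu\circ\Phi_h$ has finite energy for a.e.\ $h$.

\step2{The connection}
The map $\Phi_h$ is an orientation preserving diffeomorphism from $\R^n\setminus\overline B(h,3)$ onto $\R^n\setminus\{h\}$. The derivative of its inverse at $y\in B_6$ is at most $C/|y-h|$. Let $R'$ be the image of $R$ under this inverse. Since $d<n$, the average of $\M(R')$ over $h$ is at most $C\M(R)$.

Fix a Lipschitz map $\gamma_0:S\to\R^n$, and let $\gamma=\gamma_0+y+h$ have values in $\O$. Then $\Phi_h\circ\gamma=\Phi\circ(\gamma_0+y)+h$. By Fubini's theorem, for a.e.\ $(y,h)$ the generic properties hold for both $\gamma$ and $\Phi_h\circ\gamma$. By the definition of the charge,
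\[
c_{u\circ\Phi_h}(\gamma)=c_u(\Phi_h\circ\gamma)=-T\cdot(\Phi_h\circ\gamma).
\]
Write $T=\theta[D]+R+T_0$, where $T_0$ is carried by the complement of $B_6$. We have $T_0\cdot(\Phi_h\circ\gamma)=T_0\cdot\gamma$ and $R\cdot(\Phi_h\circ\gamma)=R'\cdot\gamma$. Moreover $[D]\cdot(\Phi_h\circ\gamma)=[D]\cdot\gamma$, because the affine homotopy from $\gamma$ to $\Phi_h\circ\gamma$ avoids $\partial D$.

Thus, for a.e.\ $h$, the chain $T-R+R'$ satisfies \eqref{conn} for a.e.\ translate of $\gamma_0$. We let $\gamma_0$ range over the piecewise affine maps with rational vertices, and we apply Lemma \ref{cont} a). Finally, we select $h$ by Markov's inequality.
\end{proof}

\begin{lemm}\label{onestep}
There is $c>0$ with the following property. If $T$ is a connection of $u$ and $\delta>0$, then there is $v\in\wsp(\O;N)$, with a connection $T'$, such that $|\{v\ne u\}|\le\delta$ and
\[
\M(T')\le(1-c)\M(T),\quad E(v)+\kappa\M(T')\le E(u)+\kappa\M(T)+\delta,\quad E(v-u)\le C\M(T)+\delta.
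\]
\end{lemm}

\begin{proof}
Let $\ve>0$ be small. By \eqref{disc} and the Vitali covering theorem, there are finitely many disjoint closed balls $B_i=\overline B(x_i,10r_i)\subset\O$, with $r_i\le\ve$ and $\theta_i=\theta(x_i)\neq0$, which carry at least half of the mass of $T$ and satisfy the following.
\begin{enumerate}[a)]
\item The ratio between $\M(T\llcorner B_i)$ and $\|\theta_i\|\,\omega_d(10r_i)^d$ lies in $[1/2,2]$.
\item There is a disc $D_i$ of center $x_i$, radius $7r_i$ and slope $\le\ve$, such that $R_i=(T-\theta_i[D_i])\llcorner B(x_i,6r_i)$ has mass at most $\ve\|\theta_i\|r_i^d$.
\end{enumerate}
Let $m_0=\sum\|\theta_i\|\,\omega_dr_i^d$. By a), we have $\M(T)/(4\cdot10^d)\le m_0\le\M(T)$. Since $\|\theta_i\|\ge1/C$, we also have $\sum|B_i|\le C\ve^k\M(T)$.

Apply Lemma \ref{open} in each ball in turn, and let $u'$ be the resulting map. The modifications have disjoint supports, so that
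\[
E(u'-u)\le C\int_{\bigcup B_i}e_u\to0\quad\text{as }\ve\to0.
\]
Next apply Lemma \ref{dipole} to each of the concentric discs $D_i'\subset D_i$ of radius $r_i$, in turn. By Lemma \ref{base}, we may use bubbles of energy at most $(1+\ve)\|\theta_i\|$. The maps $W_\eta$ have bounded energy and tend to $0$ a.e. By the Brezis--Lieb lemma \cite{BLieb}, applied to difference quotients, we have $E(w+W_\eta)=E(w)+E(W_\eta)+o(1)$ for each fixed $w\in\wsp$. Taking the successive parameters $\eta$ small, we obtain a map $v$ such that, as $\ve\to0$,
\[
E(v)\le E(u)+\kappa m_0+o(1),\qquad E(v-u)\le\kappa m_0+o(1).
\]
This map has the connection $T'=T+\sum(R_i'-R_i-\theta_i[D_i'])$. In $B(x_i,6r_i)$ we have $T=\theta_i[D_i]+R_i$ and $T'=\theta_i[D_i\setminus D'_i]+R_i'$. Therefore $\M(T')\le\M(T)-(1-C\ve)m_0$. The lemma follows by taking $\ve$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t5}]
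Starting from $v_0=u$ and $T_0=T$, apply Lemma \ref{onestep} repeatedly, with $2^{-i}\delta$ at the $i$-th step. We obtain maps $v_i$ with connections $T_i$ such that $\M(T_i)\le(1-c)^i\M(T)$. The energies $E(v_{i+1}-v_i)$ and the measures $|\{v_{i+1}\ne v_i\}|$ decay geometrically. Hence $v_i$ converges in $\wsp$ to a map $v$ such that $|\{v\ne u\}|\le\delta$ and $E(v)\le E(u)+\kappa\M(T)+\delta$. By Lemma \ref{cont} b), $c_v=0$.
\end{proof}

\end{document}
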